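# Counterexamples to Viana's conjecture: non-zero Lyapunov exponents without physical or SRB measures

Claude

*Autonomous unpublished manuscript*

**Abstract.** Viana conjectured that a smooth map with only non-zero Lyapunov exponents at Lebesgue almost every point has a physical measure. We show that this is false for Lyapunov exponents in the usual sense. Every closed connected manifold of dimension $d\ge2$ carries a $C^\infty$ diffeomorphism for which almost every point is Lyapunov regular, with the same simple non-zero exponents, and which has neither a physical nor an SRB measure. The number of positive exponents can be any $u<d$, except in the case $(d,u)=(2,1)$, which a theorem of Burguet excludes. We also construct a $C^\infty$ local diffeomorphism of $\mathbb T^4$ with all exponents positive almost everywhere and no absolutely continuous invariant probability measure.

## 1. Introduction

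Let $f$ be a smooth map of a closed connected $d$-manifold $M$. "Almost every" and "null" refer to volume unless another measure is named.

A probability measure $\mu$ is *physical* if $\frac1n\sum_{t<n}\delta_{f^tz}\to\mu$ for a set of points $z$ of positive volume. An invariant probability measure of a diffeomorphism is *SRB* if it has a positive exponent almost everywhere and absolutely continuous conditional measures on unstable manifolds.

We call $z$ *regular with exponents* $\chi_1\ge\dots\ge\chi_d$ if, for each $r$, the $r$-th singular value of $Df^n(z)$ is $\exp(n\chi_r+o(n))$ as $n\to+\infty$. This is forward Lyapunov regularity. It implies that $\lim\frac1n\log|Df^n(z)v|$ exists for every $v\neq0$ and is one of the $\chi_r$ [Ru, Prop. 1.3].

> **Conjecture** (Viana, ICM 1998 [Vi]). If a smooth map has only non-zero Lyapunov exponents at Lebesgue almost every point, then it admits some SRB measure.

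In [Vi], "SRB" means "physical". We treat both meanings.

### Previous results

Climenhaga and Pesin [CP] introduced *effective hyperbolicity*, a strengthening of non-vanishing exponents. With Dolgopyat they showed that it yields SRB measures [CDP]. Other sufficient conditions, which add regularity, recurrence or averaged expansion to non-vanishing exponents, are in [Ts, ABV, CLP, BO, Pi]. The strongest results for $C^\infty$ maps are the following.

* In dimension one, a positive exponent on a set of positive length gives an absolutely continuous invariant probability measure (Delplanque [De]).
* For surface diffeomorphisms, a positive upper exponent on a set of positive area gives a physical SRB measure (Burguet [Bu2]; another proof is in [BCS]).
* In any dimension, Ben Ovadia and Burguet [BB] prove the conjecture for diffeomorphisms with a different definition of the exponents. Their exponents involve averages along the orbit of quantities computed from $Df^q$, with $q$ fixed before $n\to\infty$. They agree with the usual exponents at typical points of invariant measures, but need not do so at an arbitrary regular point.

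In the negative direction, a single positive exponent does not suffice in finite smoothness [Bu1] or in higher dimensions [BB]. Near homoclinic tangencies there are open sets on which time averages or exponents fail to exist [CV, KS, KLNS]. To our knowledge, no $C^\infty$ example was known that satisfies the hypothesis of the conjecture and violates its conclusion.

### New results

**Theorem A.** *Let $d=\dim M\ge2$ and $0\le u\le d-1$, with $(d,u)\ne(2,1)$. There are a $C^\infty$ diffeomorphism $f$ of $M$ and numbers*
$$\chi_1>\dots>\chi_u>0>\chi_{u+1}>\dots>\chi_d$$
*with the following properties.*

1. *Almost every point of $M$ is regular with exponents $\chi_1,\dots,\chi_d$.*
2. *The Birkhoff averages of some continuous function diverge almost everywhere. In particular, $f$ has no physical measure.*
3. *$f$ has no SRB measure, and no invariant probability measure satisfies Pesin's entropy formula.*

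The list of pairs $(d,u)$ is optimal. The pair $(2,1)$ is excluded by [Bu2]. The case $u=d$ is impossible for a diffeomorphism, since $\int|\det Df^n|$ is constant. Theorem A also shows that the hypotheses of [CDP] and [BB] cannot be replaced by non-vanishing of the usual exponents.

**Theorem B.**

*(a) If $d=\dim M\ge2$ and $0\le u\le d$, there is a $C^\infty$ map of $M$ with properties 1 and 2 of Theorem A.*

*(b) If $\dim M\ge3$, there is a $C^\infty$ local diffeomorphism of $M\times S^1$ with property 2 for which almost every point is regular, with all exponents equal to one constant $\chi>0$.*

By Birkhoff's theorem these maps have no absolutely continuous invariant probability measure. So (b) disproves the version of the conjecture for local diffeomorphisms stated in [Pi, Conjecture 2].

### Idea of the proof

We build a horseshoe with a flat fold. Almost every orbit eventually makes excursions from the fold, the $k$-th of which follows a prescribed word of length $4k^2$. Each excursion permutes the coordinate directions. Expansion and contraction are therefore shared among the directions, on time scales that tend to infinity. Lyapunov exponents see this sharing, but invariant measures do not.

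The linear example in [CP, §12.1], where two directions expand at different times, is a bounded-time model of this effect. Exchanging directions to alter exponents goes back to Mañé and Bochi [Bo]. Steering an open set through a horseshoe by perturbing a tangency goes back to Colli and Vargas [CV]. The main work here is to control almost every point of $M$, and every invariant measure, while a Plykin attractor supplies the expansion.

### Results used without proof

* **Disc theorem** [Hi, Ch. 8, §3]. Two orientation-preserving embeddings of a closed $n$-ball in the interior of a connected oriented $n$-manifold differ by a diffeomorphism compactly supported in that interior. For $n\ge2$ the same holds for a finite disjoint union of balls.
* **Plykin's attractor** [Pl]. There is an orientation-preserving $C^\infty$ diffeomorphism of $S^2$ whose non-wandering set consists of finitely many fixed sources and a mixing hyperbolic attractor with one-dimensional unstable bundle.
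* **Large deviations** [Ki, Yo]. Let $U$ be relatively compact in the basin of a transitive $C^2$ hyperbolic attractor with SRB measure $\mu$. For continuous $\psi$ and $\varepsilon>0$, the volume of the set of points of $U$ whose $n$-th Birkhoff average differs from $\int\psi\,d\mu$ by more than $\varepsilon$ is exponentially small in $n$.
* **Ledrappier–Young** [LY]. For a $C^2$ diffeomorphism, Pesin's formula holds if and only if the conditional measures on unstable manifolds are absolutely continuous. By Ruelle's inequality, this property passes to almost every ergodic component.

## 2. The construction

Put $L=10^4$, $p=d!$ and $\Sigma=\bigcup_{t\in\mathbb Z}L^t[\tfrac12,6]$. An element of $\Sigma$ and an element of $\sqrt L\,\Sigma$ differ by a factor greater than $2$. Hence
$$|s|\in\Sigma,\quad |s'|\in\sqrt L\,\Sigma\quad\Longrightarrow\quad|s-s'|\ge\tfrac12\max(|s|,|s'|).\tag{1}$$

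### 2.1. Words

Let $I_A,I_P,I_B,I_0$ be the closed intervals of radius $4/L$ centred at $-3,-2,-1,0$. The maps
$$T_A(x)=-L(x+3),\qquad T_P(x)=L(x+2),\qquad T_B(x)=-L(x+1)$$
send $I_A,I_P,I_B$ onto $[-4,4]$. Together they define a map $T$. The points whose $T$-orbit is defined forever form a null Cantor set $K$.

Let $W$ be a finite, possibly empty, word in $A,P,B$. Let $J_W$ be the interval of points that follow the itinerary $W$ and then land in $I_0$. The corresponding branch $T_W:J_W\to I_0$ is affine and onto, with slope $\pm L^{|W|}$. Let $c_\infty$ be the fixed point of $T_P$, and put $W_\infty=PPP\cdots$ and $J_{W_\infty}=\{c_\infty\}$.

Two points in different intervals among $I_A,I_P,I_B,I_0$ are at a distance in $[\frac12,6]$. So if $W\ne W'$ have a longest common prefix of length $\ell$, then
$$|x-x'|\in L^{-\ell}[\tfrac12,6]\subset\Sigma\qquad(x\in J_W,\ x'\in J_{W'}).\tag{2}$$

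For $k\ge1$ let $W_k=P^{k^2}V_kA^{k^2}$, where
$$V_k=\begin{cases}A^{2k^2}&\text{if }p\nmid k,\\ A^{k^2}B^{k^2}&\text{if }p\mid k\text{ and }(2m)!\le k<(2m+1)!\text{ for some }m,\\ (AB)^{k^2}&\text{otherwise.}\end{cases}$$
Thus $|W_k|=4k^2$. Define $c_k\in J_{W_k}$ by $T_{W_k}(c_k)=2L^{-k-1}$. Then $|c_k-c_\infty|\le8L^{-k^2}$.

### 2.2. The fold function

The *ramps of level* $l\ge1$ are the two intervals $\pm[L^{-l},L^{-l}+L^{-10l}]$. The *plateaus* are
$$\Pi_1=[L^{-1}+L^{-10},\,6],\qquad \Pi_k=\{x:\ L^{-k}+L^{-10k}\le|x|\le L^{-k+1}\}\quad(k\ge2).$$
Define $\varphi:[-\frac12,6]\to[-5,0]$ as follows. Put $\varphi=c_k$ on $\Pi_k$, put $\varphi(0)=c_\infty$, and put $\varphi=-5$ to the left of all the ramps.

On each ramp, interpolate between the two end values by an affinely rescaled copy of a fixed smooth step $\psi$. We take $\psi=0$ on $(-\infty,0]$, $\psi(1-s)=1-\psi(s)$, and $\psi'$ non-decreasing on $(-\infty,\frac12]$.

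On a ramp of level $l$, the $r$-th derivative of $\varphi-c_\infty$ is $O_r(L^{-l^2+10lr})$. This tends to zero faster than any power of $|x|$, so $\varphi$ is $C^\infty$.

On each ramp $|\varphi'|$ is unimodal. Also $\psi\le\psi'$ on $[0,\frac12]$. So for each $x$ in a ramp of level $l$, one of the two end values $c$ satisfies
$$|\varphi'(x)|\ge L^{10l}|\varphi(x)-c|.\tag{3}$$

**Lemma 1.** *For each ramp $R$ of level $l$ there are numbers $\rho(R,W)>0$, indexed by the finite words, with $\sum_W\rho(R,W)\le L^{4l}$ and the following property. Suppose that $x\in R$, that $|s|\in\sqrt L\,\Sigma$, that $x'=\varphi(x)+s\in J_W$, and that $T_Wx'$ lies in a ramp. Then*
$$|\varphi'(x)|\ge\tfrac12L^{10l}\max\Big(|s|,\ \frac{L^{-|W|}}{\rho(R,W)}\Big).$$

*Proof.* Let $c$ be an end value of $\varphi$ on $R$. In each of the following cases, $|x'-c|\in\Sigma$ and $|x'-c|\ge L^{-|W|}/\rho_c(W)$.

* If $c=-5$, then $|x'-c|\in[\frac12,6]$. Put $\rho_c(W)=2L^{-|W|}$.
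* If $c=c_k$ and $W\ne W_k$, use (2) and put $\rho_c(W)=2L^{\ell-|W|}$.
* If $c=c_k$ and $W=W_k$, note that the distance from $2L^{-k-1}$ to any point of any ramp lies in $\Sigma$ and is at least $\frac12L^{-k-1}$. Put $\rho_c(W)=2L^{k+1}$.

We have $\sum_{t\ge0}2\cdot3^tL^{-t}\le3$. So $\sum_W\rho_c(W)$ is at most $3$ when $c=-5$, and at most $3(4k^2+1)+2L^{k+1}\le3L^{k+1}$ when $c=c_k$. Here $k\le l+1$.

Let $\rho(R,W)$ be the sum of $\rho_c(W)$ over the two end values. Its sum over $W$ is at most $6L^{l+2}\le L^{4l}$. Finally, apply (3), and then apply (1) to $\varphi(x)-c=(x'-c)-s$. ∎

### 2.3. A horseshoe with a fold

Write $\mathbb B^n(r)$ for the closed ball of radius $r$ about $0$ in $\mathbb R^n$. Let $Y=\mathbb B^{d-1}(10)$ and $Q=[-6,6]\times Y$. Points of $Q$ are $(x,y)$, with $y=(y_1,y')=(y_1,\dots,y_{d-1})$. The coordinate vectors are $e_0=\partial_x$ and $e_1,\dots,e_{d-1}$.

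Put $h_A=0$, $h_P=1$, $h_B=2$. Choose a smooth embedded arc $\gamma:[-6,6]\to[-5,5]\times[0,9]$ such that:

* $\gamma(x)=(T_ax,h_a)$ on $I_a$, for $a=A,P,B$;
* $\gamma(x)=(\varphi(x),3+x)$ for $x\ge-\frac12$;
* elsewhere the first coordinate of $\gamma$ has absolute value at least $4$, and it is positive to the left of $I_A$.

Such an arc starts at $(5,0)$ and runs left at height $0$, right at height $1$, and left at height $2$. It then climbs to $(-5,\frac52)$. All its turns are made where the first coordinate has absolute value at least $4$.

Choose a smooth vector field $\zeta$ along $\gamma$ with $\det(\gamma',\zeta)>0$. We take $\zeta=(0,-1)$ on $I_A\cup I_B$, $\zeta=(0,1)$ on $I_P$, and $\zeta=(-1,0)$ for $x\ge-\frac12$.

Fix $\kappa\le L^{-20}$ of the form $L^{-m-1/2}$, with $m\in\mathbb N$. Take it so small that $10\kappa|\zeta|\le\frac14$ and that
$$\Gamma(x,y)=(\gamma(x)+y_1\zeta(x),\ y')$$
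embeds $[-6,6]\times\kappa Y$ in the interior of $Q$.

Put $Y_a=h_ae_1+\kappa Y$. In §2.5 we choose embeddings $g_a:Y\to Y_a$, with $g_P$ preserving orientation and $g_A,g_B$ reversing it.

The space of orientation-preserving embeddings $Y\to\kappa Y$ is path connected. So there is a smooth path $G_x$ in this space for which $F(x,y)=\Gamma(x,G_xy)$ satisfies
$$F(x,y)=(T_ax,\ g_ay)\qquad(x\in I_a,\ a=A,P,B),\tag{4}$$
$$F(x,y)=\big(\varphi(x)-\kappa y_1,\ \ 3e_1+(x,\kappa y')+\omega(x)\big)\qquad(x\ge-\tfrac12),\tag{5}$$
with $\omega=0$. This $F$ is an orientation-preserving embedding of $Q$ in its interior.

We now add the perturbation
$$\omega(x)=\sum_{k\ge1}\beta(L^kx)\,\omega_k,\qquad\omega_k\in\mathbb B^{d-1}(\delta L^{-k^{3/2}}).$$
Here $\beta:\mathbb R\to[0,1]$ is smooth, is supported in $(\frac32,\frac52)$, and equals $1$ on $[\frac74,\frac94]$. The function $\omega$ is $C^\infty$ and vanishes near each ramp. For small $\delta\le\frac18$, the map $F$ is still an embedding of $Q$ in its interior. The vectors $\omega_k$ will be chosen in §4.

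The map $F$ sends $I_0\times Y$ into $[-6,6]\times Y_0$, where
$$Y_0=3e_1+I_0\times\mathbb B^{d-2}(\tfrac18).$$

### 2.4. The source of expansion

**Lemma 2.** *There are a closed elliptical disc $\mathbb D\subset\mathbb R^2$, an orientation-preserving smooth embedding $\Phi:\mathbb D\to\operatorname{int}\mathbb D$, a disc $U$ with closure in $\operatorname{int}\mathbb D\setminus\Phi(\mathbb D)$, and numbers $\lambda>0>\lambda'$ with the following property. For each $\varepsilon>0$, the three quantities*
$$\tfrac1n\log\|D\Phi^n\|-\lambda,\qquad\tfrac1n\log|(D\Phi^n)_{11}|-\lambda,\qquad\tfrac1n\log\det D\Phi^n-(\lambda+\lambda')$$
*have absolute value at most $\varepsilon$ on $U$, outside a set whose area is exponentially small in $n$. The number $\lambda$ can be taken arbitrarily large.*

*Proof.* Restrict Plykin's map to the complement of a small repelling disc around a source, and identify this complement with the unit disc. Choose $U$ as in the statement. Its closure lies in the basin of the attractor. Let $\lambda,\lambda'$ be the exponents of the SRB measure.

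By the invariant unstable cone field near the attractor, $\log\|D\Phi^n\|$ differs by $o(n)$, uniformly on $U$, from the Birkhoff sum of a continuous extension of $\log\|D\Phi|_{E^u}\|$. The large deviation theorem therefore controls the first and third quantities.

For any non-zero $2\times2$ matrix $C$, the pairs of unit vectors $(v,v')$ with $|\langle v',Cv\rangle|<t\|C\|$ have measure $O(\sqrt t)$. Indeed, for such a pair either $|Cv|<\sqrt t\|C\|$ or $|\langle v',Cv\rangle|<\sqrt t|Cv|$. Apply Fubini's theorem, Markov's inequality and the Borel–Cantelli lemma. We find that for almost every $(v,v')$ and every rational $\varepsilon>0$, the set
$$\{\xi\in U:\ |\langle v',D\Phi^n(\xi)v\rangle|<\exp(-\varepsilon n)\|D\Phi^n(\xi)\|\}$$
has area at most $\exp(-\varepsilon n/4)$ for all large $n$.

Choose such a pair with $\langle v',v\rangle\ne0$. Take linear coordinates whose first basis vector is $v$ and whose second is orthogonal to $v'$. Then $(D\Phi^n)_{11}=\langle v',D\Phi^nv\rangle/\langle v',v\rangle$, which controls the second quantity. Replacing $\Phi$ by a power makes $\lambda$ large. ∎

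### 2.5. The fibre maps

Fix an integer power $b$ of $L$ with $b<\kappa$. We will choose integer powers $b_1,\dots,b_{d-1}\le b$ of $L$, and a small $\eta>0$. Put
$$g_A(y)=\operatorname{diag}(-b_1,b_2,\dots,b_{d-1})\,y,\qquad g_B(y)=2e_1+\operatorname{diag}\big(\exp(-\eta r)\big)_{r=1}^{d-1}\;g_A(y).$$
Along with $g_P$ we define a permutation $\sigma$ of $\{0,\dots,d-1\}$ and numbers $\nu_0,\dots,\nu_{d-1}$, which will be growth rates. We always have $\nu_0=4\log L$. We write $\bar\nu_r$ for the mean of $\nu$ over the cycle of $\sigma$ containing $r$.

**Case $u=0$.** Take all $b_r=b$ and $g_P(y)=e_1+by$. Let $\sigma$ be the transposition $(0\,1)$, and put $\nu_r=4\log b$ for $r\ge1$. Then every $\bar\nu_r$ is negative.

**Case $u\ge1$, so $d\ge3$.** Let $\sigma$ have exactly two cycles, of lengths $u$ and $d-u$, and satisfy $\sigma(1)=0$. Choose non-zero indices $i$ in the first cycle and $j$ in the second. Take $b_r=b$ for $r\ne j$, and put
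$$\nu_i=3\log b_i+\lambda,\qquad\nu_j=3\log b_j+\lambda',\qquad\nu_r=3\log b_r\quad(r\ne0,i,j).$$
First choose $\Phi$ with $\lambda$ large, and then choose $b_j$ small, so that
$$\bar\nu_i>0>\bar\nu_j,\qquad\bar\nu_i-\bar\nu_j>\lambda-\lambda'+2.\tag{6}$$

We design $g_P$ to send orbits coming from near $x=2L^{-k}$ to the Plykin attractor, and orbits coming from ramps to a sink. Choose three disjoint sets in the interior of $Y_P$:

* a closed ball $Y_S$;
* a homothetic copy $H$ of $[-3,3]\times\mathbb B^{d-2}(1)$, with model coordinates $\xi=(\xi_1,\xi')$;
* a homothetic copy $X$ of $\mathbb D\times\mathbb B^{d-3}(1)$, with the first and second coordinates of $\mathbb D$ along $e_i$ and $e_j$.

In $H$ let $H_0=\{|\xi_1|\le3/L\}$, and let $H_m=\{|\xi_1-m|\le\frac14\}$ for $m=-1,1,2$. Prescribe $g_P$ as follows.

1. It maps $Y_A,Y_B,Y_S,H_{-1},H_1$ by contracting homotheties onto disjoint subsets of $Y_S$.
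2. It maps $Y_0$ into $H$ by $3e_1+y\mapsto\xi=y+\frac34e_2$.
3. It maps $H_0$ into $H$ by $\xi\mapsto(L\xi_1,\xi'/2)$.
4. It maps $H_2$ into $U\times\mathbb B^{d-3}(1)\subset X$ by an orientation-preserving affine map. The linear part sends each $e_r$ to a multiple of $e_{\pi(r)}$, where $\pi=\sigma\circ(0\,1)$. Note that $\pi$ fixes $0$.
5. It maps $X$ into $X$ by $\Phi\times\mathrm{id}$.

The domains are disjoint convex bodies, and the images are disjoint. Each map extends to an orientation-preserving embedding of a neighbourhood of its domain. By the disc theorem, these maps extend to an orientation-preserving embedding $g_P:Y\to Y_P$.

**Lemma 3.** *Let $R$ be a ramp of level $l$. Every composition of the maps $g_A,g_P,g_B$ is $L^l$-Lipschitz on $3e_1+R\times\mathbb B^{d-2}(\frac18)$. When $u\ge1$, the image of this set is disjoint from $X$.*

*Proof.* For $u=0$ all three maps are contractions. Suppose $u\ge1$. Under repeated application of $g_P$, the set is first contracted into $H_0$. Rule 3 then applies exactly $l$ times and brings it into $H_{\pm1}$. After that it is contracted into $Y_S$.

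If $g_A$ or $g_B$ is applied at any moment, the set is contracted into $Y_A$ or $Y_B$. Each of the three maps contracts each of $Y_A,Y_B,Y_S$ into one of these sets. ∎

### 2.6. The closed manifold

Take a Morse function on $M$ with exactly one local minimum, and let $f_0$ be the time-one map of its downward gradient flow. Identify a small sublevel set with a smooth convex body $Q'$ satisfying $F(Q)\cup\frac{99}{100}Q\subset\operatorname{int}Q'$ and $Q'\subset\operatorname{int}Q$.

By the disc theorem there is a diffeomorphism $\Psi$, supported in $\operatorname{int}Q'$, with $\Psi f_0=F$ on $Q'$. Put $f=\Psi f_0$.

An orbit of $f$ follows $f_0$ until it enters $Q'$, and follows $F$ afterwards. The points that never enter $Q'$ form a null set. They converge to the other critical points, which are hyperbolic fixed points with an unstable direction.

## 3. Almost every orbit follows the words $W_k$

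This section holds for every choice of the $\omega_k$. Put $\varepsilon_k=L^{-4k^2-k-2}$ and
$$\Omega_k=\{(x,y)\in Q:\ |x-2L^{-k}|\le L^{-k-1},\ \ \kappa|y_1|\le\varepsilon_k\}.$$
Call a point *trapped* if its forward orbit meets some $\Omega_k$. We call the sets $I_a\times Y$, for $a=A,P,B,0$, the *slabs*.

**Lemma 4.** *If $x\in\Pi_k$ and $\kappa|y_1|\le\varepsilon_k$, then $F(x,y)$ follows $W_k$ and lands in $\Omega_{k+1}$. Every point outside the four slabs is trapped.*

*Proof.* By (5), the next $x$-coordinate is within $\varepsilon_k$ of $c_k$. So it follows $W_k$ and lands within $L^{-k-2}$ of $2L^{-k-1}$. Since $W_k$ ends in $A^{k^2}$, any orbit that has just followed $W_k$ satisfies
$$\kappa|y_1|\le10\kappa b_1^{k^2}\le L^{-20k^2}\le\varepsilon_{k+1}.\tag{7}$$
This proves the first claim.

Since $10\kappa\le\varepsilon_1$, all points with $x>4/L$ are trapped. A point with $x$ to the left of $I_A$ is mapped to one with $x\ge\frac{15}4$, so it is trapped. Any other point outside the slabs is mapped to one with $|x|\ge\frac{15}4$, which falls under one of these two cases. ∎

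A trapped orbit therefore visits $\Omega_k,\Omega_{k+1},\dots$ in turn, following $W_k,W_{k+1},\dots$ in between.

Next suppose that an orbit goes from $I_0\times Y$ back to $I_0\times Y$ along a word $W$. Let $t\ge0$ be the length of the final run of $A$'s in $W$. Just before this run, the fibre coordinate $y^\circ$ lies in $Y_0\cup Y_P\cup Y_B$. So at the return,
$$y_1^+=(-b_1)^ty_1^\circ,\qquad y_1^\circ\in[\tfrac12,6].\tag{8}$$
In particular $|y_1^+|\in\Sigma$, that is, $\kappa|y_1^+|\in\sqrt L\,\Sigma$.

Let $S$ be the Borel set of points of $I_0\times Y$ such that:

* $|y_1|\in\Sigma$;
* the orbit stays in the slabs and visits $I_0\times Y$ infinitely often;
* at every such visit, including time zero, $x$ lies in a ramp.

By (8), the first return map to $I_0\times Y$ sends $S$ into $S$.

**Lemma 5.** *Every orbit that is not trapped meets $K\times Y$ or $S$.*

*Proof.* Such an orbit stays in the slabs. If it visits $I_0\times Y$ only finitely often, it meets $K\times Y$. Otherwise, let $(x,y)$ be any visit other than the first. By (8), $s=-\kappa y_1$ satisfies $|s|\in\sqrt L\,\Sigma$. It suffices to show that $x$ lies in a ramp.

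Suppose it does not. If $\varphi(x)=-5$, the next point is outside the slabs. So $\varphi(x)=c_k$ for some $1\le k\le\infty$, and $c_k+s\in J_W$, where $W$ is the return word. Since $|s|\notin\Sigma$, (2) forces $k<\infty$ and $W=W_k$.

The next visit therefore has $x^+=2L^{-k-1}+s'$, where $|s'|\in L^{-m}[50,600]$ for some integer $m$. If $m\ge k+2$, then $x^+\in\Pi_{k+1}$. If $m\le k+1$, then $|x^+|\in L^{-m}[48,602]$. In that case $x^+\in I_0$ gives $m\ge2$, and so $x^+\in\Pi_m$.

In both cases $x^+$ lies in a plateau of index at most $k+1$. By (7) and Lemma 4 the orbit is trapped, a contradiction. ∎

Call a pair of points $(x,y),(\tilde x,\tilde y)$, with differences $\Delta x,\Delta y$, *$c$-horizontal* if
$$|\Delta y|\le c|\Delta x|,\qquad|\Delta y_1|\le c\min(|y_1|,|\tilde y_1|)\,|\Delta x|.$$
We use the same term for a tangent vector $(\Delta x,\Delta y)$ at $(x,y)$, with $\tilde y=y$.

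For a ramp $R$ of level $l$, put $\vartheta(R,W)=4L^{-10l}\rho(R,W)$. By Lemma 1,
$$\vartheta(R,W)\le4L^{-6l},\qquad\sum_{R,W}\vartheta(R,W)\le\tfrac12.\tag{9}$$

**Lemma 6.** *Suppose that two points of $S$ are $1$-horizontal, lie over the same ramp $R$, and have the same return word $W$. Then their first returns are $\frac12$-horizontal, and $|\Delta x|\le\vartheta(R,W)|\Delta x^+|$. The same holds for $1$-horizontal tangent vectors at points of $S$.*

*Proof.* Lemma 1 applies at both points. Since $|\varphi'|$ is unimodal on $R$,
$$|\Delta\varphi|\ge\tfrac12L^{10l}\max\Big(\kappa\min(|y_1|,|\tilde y_1|),\ \frac{L^{-|W|}}{\rho(R,W)}\Big)|\Delta x|.$$
The first term in the maximum gives $\kappa|\Delta y_1|\le\frac12|\Delta\varphi|$. The second then gives
$$|\Delta x^+|=L^{|W|}\,|\Delta\varphi-\kappa\Delta y_1|\ge|\Delta x|/\vartheta(R,W).$$

Just after the fold, the fibre coordinates differ by at most $2|\Delta x|$. By Lemma 3 and (9), at all times up to the return they differ by at most $2L^l|\Delta x|\le\frac14|\Delta x^+|$. This is the first inequality required.

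For the second, apply (8) to both orbits:
$$|\Delta y_1^+|\le\tfrac14b_1^t|\Delta x^+|\le\tfrac12\min(|y_1^+|,|\tilde y_1^+|)\,|\Delta x^+|.$$
The computation for tangent vectors is identical. ∎

**Proposition 7.** *Suppose that every pair of points of a set $C\subset Q$ is $1$-horizontal. Then the projection of $C\cap S$ to the $x$-axis is null. Consequently, almost every point of $M$ is trapped.*

*Proof.* Partition $C\cap S$ according to the ramps and words $(R_1,W^{(1)}),\dots,(R_n,W^{(n)})$ of the first $n$ excursions. Since $I_0$ has length less than $1$, Lemma 6 shows that each piece projects to a set of diameter at most $\prod_t\vartheta(R_t,W^{(t)})$. By (9) these diameters sum to at most $2^{-n}$. This proves the first claim.

Apply it to the lines $y=\text{const}$. By Fubini's theorem $S$ is null. The set $K\times Y$ is also null, so Lemma 5 and §2.6 give the second claim. ∎

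## 4. The Lyapunov exponents

**Lemma 8.** *Let $M_k=E_k\Lambda_kE_k'$, for $k\ge k_0$, be invertible matrices. Suppose that $E_k,E_k'\to\mathrm{Id}$ and that $\Lambda_k$ is diagonal, with entries $\pm\exp((\mu_r+o(1))k^2)$. Then, up to order, the singular values of $M_n\cdots M_{k_0}$ are $\exp\big((\mu_r+o(1))\sum_{k\le n}k^2\big)$.*

*Proof.* The hypothesis passes to exterior powers, so it suffices to treat the norm. The upper bound is immediate.

For the lower bound, write $v=v^++v^-$, where $v^+$ consists of the coordinates with $\mu_r=\mu_{\max}$. For large $k$, the matrix $E_k'$ maps the cone $\{|v^-|\le|v^+|\}$ into $\{|v^-|\le2|v^+|\}$. Next, $\Lambda_k$ maps this into $\{|v^-|\le\frac12|v^+|\}$, and $E_k$ maps that back into the first cone. Vectors in the first cone grow under $M_k$ by the factor $\exp((\mu_{\max}+o(1))k^2)$. Finitely many invertible initial factors do not affect the conclusion. ∎

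Consider a trapped orbit. For large $k$, let $z_k$ be its position $k+3$ steps after the visit to $\Omega_k$. These steps are the fold and the first $k+2$ letters $P$. There remain $m_k=k^2-k-2$ letters $P$ in $W_k$, and $z_{k+1}=F^{4k^2+2}(z_k)$. Put
$$M_k=DF^{4k^2+2}(z_k).$$
We first treat the case $u\ge1$.

### Choice of $\omega$

After the fold, the fibre coordinate undergoes rule 2 once and rule 3 exactly $k$ times. It is then in $H_2$, because $|L^kx-2|\le1/L$ on $\Omega_k$ and $L^k|\omega_k|\le\frac18$. Rule 4 now applies. So the fibre coordinate of $z_k$ lies in $U\times\mathbb B^{d-3}(1)$, and the next $m_k$ steps apply $\Phi\times\mathrm{id}$.

Choose the $\omega_k$ independently and uniformly in their balls, and fix an initial point in some $\Omega_{k_0}$. The point at which its orbit visits $\Omega_k$ depends only on the $\omega_t$ with $t<k$. Given these, the fibre coordinate of $z_k$ is an affine function of $\omega_k$, with Jacobian $\exp(O(k))$. Its conditional density is therefore at most $\exp(O(k^{3/2}))$.

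For fixed $\varepsilon$, the exceptional set in Lemma 2 with $n=m_k$ has area at most $\exp(-ck^2)$, for some $c>0$ and all large $k$. So the probabilities of landing in these sets are summable.

Apply the Borel–Cantelli lemma for each rational $\varepsilon$, and then Fubini's theorem. We obtain one sequence $(\omega_k)$, which we now fix, with the following property. For almost every point of every $\Omega_{k_0}$, the three quantities of Lemma 2, evaluated at $z_k$ with $n=m_k$, tend to zero. By Proposition 7 this holds along almost every orbit in $M$. Fix such an orbit.

### The matrices $M_k$

Factor the derivative of $\Phi^{m_k}$ at $z_k$ as
$$\begin{pmatrix}a_{11}&a_{12}\\a_{21}&a_{22}\end{pmatrix}=\begin{pmatrix}a_{11}&0\\0&\det/a_{11}\end{pmatrix}\begin{pmatrix}1&0\\\alpha_k&1\end{pmatrix}\begin{pmatrix}1&\alpha_k'\\0&1\end{pmatrix},$$
where $\alpha_k=a_{11}a_{21}/\det$ and $\alpha_k'=a_{12}/a_{11}$. The two diagonal entries have absolute values $\exp((\lambda+o(1))k^2)$ and $\exp((\lambda'+o(1))k^2)$. Also
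$$|\alpha_k|\le\exp((\lambda-\lambda'+o(1))k^2),\qquad|\alpha_k'|\le\exp(o(k^2)).$$

Every other derivative between $z_k$ and $z_{k+1}$ sends coordinate axes to coordinate axes. On $\Omega_{k+1}$ the functions $\varphi$ and $\omega$ are constant, so the fold exchanges the axes $0$ and $1$. Rule 4 permutes the axes by $\pi$. All remaining factors are diagonal. The total permutation is $\pi\circ(0\,1)=\sigma$.

The fold and the $O(k)$ steps after it contribute factors $\exp(O(k))$. The word $V_kA^{k^2}$ has $3k^2$ letters. Of these, $k^2$ are $B$ if $p\mid k$, and none is $B$ otherwise. Hence
$$M_k=\Lambda_kN_kN_k',\qquad\Lambda_ke_r=\pm\exp\big((\nu_r-\eta r\mathbf 1_{p\mid k}+o(1))k^2\big)\,e_{\sigma(r)}.\tag{10}$$
Here $N_k$ sends $e_i$ to $e_i+\alpha_ke_j$, and $N_k'$ sends $e_j$ to $e_j+\alpha_k'e_i$. Each fixes the other basis vectors.

For $u=0$, take $\omega=0$. Then (10) holds on every trapped orbit, with $N_k=N_k'=\mathrm{Id}$.

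### A moving basis

Choose numbers $t_r$ with $t_{\sigma(r)}-t_r=\nu_r-\bar\nu_r$. There is one free constant on each cycle. So when $u\ge1$ we may take $t_i=0$ and $t_j=-1$.

Let $\tau_k$ be the fractional part of $(k-1)/p$, so that $\tau_{k+1}-\tau_k=\frac1p-\mathbf 1_{p\mid k}$. At $z_k$ use the basis
$$v_{k,r}=\exp\big((t_{\sigma^k(r)}+\eta r\tau_k)k^2\big)\,e_{\sigma^k(r)},\qquad0\le r\le d-1.$$
Since $\sigma^k=\mathrm{id}$ when $p\mid k$, (10) gives
$$\Lambda_kv_{k,r}=\pm\exp\big((\mu_r+o(1))k^2\big)\,v_{k+1,r},\qquad\mu_r=\bar\nu_r-\frac{\eta r}p.\tag{11}$$
So $\Lambda_k$ is diagonal in these bases.

Write $M_k=(\Lambda_kN_k\Lambda_k^{-1})\Lambda_kN_k'$. In the new bases, the off-diagonal entry of $N_k'$ has absolute value at most
$$\exp\big((-1+O(\eta)+o(1))k^2\big).$$
That of $\Lambda_kN_k\Lambda_k^{-1}$ has absolute value at most
$$\exp\big((\lambda-\lambda'+1+\bar\nu_j-\bar\nu_i+O(\eta)+o(1))k^2\big).$$
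The constants in $O(\eta)$ depend only on $d$. By (6), both entries tend to zero if $\eta$ is small.

For small $\eta>0$ the numbers $\mu_r$ are also distinct and non-zero, and exactly $u$ of them are positive. These conditions on $\eta$ involve only $d$ and the $\nu_r$, so $\eta$ can be fixed before $F$ is built.

Lemma 8 now applies. The change of basis at $z_n$ and its inverse have norm $\exp(O(n^2))$, while the elapsed time is $(4+o(1))\sum_{k\le n}k^2$. So along the points $z_n$, the singular values grow at the rates $\mu_r/4$ per iterate.

The gaps between these times have length $O(n^2)=o(n^3)$. Each step multiplies any singular value by at most $\sup\|Df\|$. Comparing an intermediate time with the preceding and the following $z_n$ gives the same rates at all times. This proves property 1 of Theorem A.

## 5. No physical measure and no SRB measure

**Proof of property 2.** Let $\phi$ be continuous, equal to $1$ on the slab $I_B\times Y$, and equal to $0$ on the other three slabs. Along a trapped orbit, the Birkhoff sums of $\phi\cdot(\phi\circ f)$ count the occurrences of $BB$ in the itinerary, up to a bounded error.

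By the definition of $V_k$, the averages up to the visit to $\Omega_{(2m+1)!}$ tend to $1/(4p)$. The averages up to the visit to $\Omega_{(2m)!}$ tend to $0$. Almost every point is trapped, so the averages diverge almost everywhere. ∎

**Proof of property 3.** By the Ledrappier–Young theorem, it suffices to show that every ergodic measure $\mu$ has a positive exponent and is not SRB. This is clear for the Dirac masses at the fixed points outside $Q'$. So assume $\mu(Q')=1$.

No point of $\Omega_k$ returns to $\Omega_k$. By Poincaré recurrence the trapped set has $\mu$-measure zero. By Lemma 5, either $\mu(K\times Y)=1$ or $\mu(S)>0$. In each case we find a set of positive $\mu$-measure that has zero volume in every unstable manifold.

Suppose $\mu(K\times Y)=1$. On this set $DFe_0=\pm Le_0$, so $e_0$ lies in the unstable Oseledets space $E^u(z)$ for $\mu$-almost every $z$. The coordinate $x$ is then a submersion on $W^u(z)$ near $z$. So $K\times Y$ has zero leaf volume near $z$. Each leaf is second countable, so the set of these points $z$ has zero volume in every leaf.

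Suppose $\mu(S)>0$. By Lemma 6 and (9), the $x$-component of a $1$-horizontal vector at least doubles at each return to $S$. Returns have positive frequency, so $\mu$ has a positive exponent.

Take a $\mu$-typical $z\in S$. Its $1$-horizontal cone has non-empty interior, because $y_1\ne0$. So the cone contains a vector $v$ with a non-zero component in $E^u(z)$. The angle between $Df^nv$ and $E^u(f^nz)$ tends to zero. At every return, $Df^nv$ is $\frac12$-horizontal. By recurrence, $|y_1|$ is bounded away from zero along infinitely many returns. Hence, at some return, $E^u$ meets the interior of the $1$-horizontal cone.

It follows that the set $S'\subset S$ of points where $E^u$ meets the interior of this cone has positive $\mu$-measure. Near a point $z\in S'$, foliate $W^u(z)$ smoothly by short curves almost tangent to such an interior vector. Any two points of one curve are $1$-horizontal. By Proposition 7, each curve meets $S$ in a set of length zero. By Fubini's theorem, $S$ has zero leaf volume near $z$. As before, $S'$ has zero volume in every leaf.

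In both cases $\mu$ is not SRB. This completes the proof of Theorem A. ∎

## 6. Proof of Theorem B

Section 3 uses invertibility only to know that preimages of null sets are null. Section 4 also needs $Df$ to be invertible along almost every orbit. Both facts hold for any smooth map whose critical set is null.

### (a) Smooth maps

The case $u=0$ is part of Theorem A, so let $1\le u\le d$. Take all $b_r=b$, and let $\sigma$ be a $d$-cycle with $\sigma(1)=0$. Use rules 1–5 with the following changes.

* The set $X$ is a copy of $[-1,1]\times\mathbb B^{d-2}(1)$, and rule 4 maps $H_2$ into its interior.
* The map $\Phi$ is the Chebyshev polynomial $\cos t\mapsto\cos Nt$, acting on the first coordinate of $X$.
* If $d=2$, the term $\frac34e_2$ is omitted from rule 2.

Extend the rules to a smooth map $g_P:Y\to Y_P$, not necessarily injective. Construct $G_x$ by convex interpolation. Glue $F$ to $f_0$ across an outer collar of $Q'$ by convex interpolation, with values in $\operatorname{int}Q'$.

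Where the maps are prescribed, their critical sets are null. By Thom's transversality theorem, generic choices of the three interpolations make the whole critical set of $f$ null. Lemma 3, §3 and the proof of property 2 are unchanged.

We have $(\Phi^n)'(\cos t)=N^n\sin(N^nt)/\sin t$. So $\frac1n\log|(\Phi^n)'|$ is within $\varepsilon$ of $\log N$ outside a set of exponentially small length. Choose $\omega$ as in §4. Then (10) holds along almost every orbit, with $N_k=N_k'=\mathrm{Id}$ and
$$\nu_0=4\log L,\qquad\nu_1=3\log b+\log N,\qquad\nu_r=3\log b\quad(r\ge2).$$
Take $N$ so large that the mean $\bar\nu$ of these numbers is positive.

There are no off-diagonal terms, so $\eta$ need not be small. By (11), the exponents are $\frac14(\bar\nu-\eta r/p)$ for $0\le r<d$. With $\eta=p\bar\nu/(u-\frac12)$ they are distinct and non-zero, and exactly $u$ of them are positive. ∎

### (b) Local diffeomorphisms

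Let $d=\dim M\ge3$. Build the diffeomorphism $f$ using rules 1–5 with these choices:

* all $b_r=b$, $\eta=0$ and $(i,j)=(1,2)$;
* $\sigma$ is a $d$-cycle with $\sigma(1)=0$;
* $\Phi(\xi)=\xi/2$ on the unit disc $\mathbb D$, and $U$ is a disc with closure in $\operatorname{int}\mathbb D\setminus\Phi(\mathbb D)$.

Choose a small ball $Z$ in the interior of $U\times\mathbb B^{d-3}(1)\subset X$, with centre $y^*$ and radius $4r_*$. Arrange that rule 4 maps $H_2$ to within $r_*$ of $y^*$. The expansion will now come from a new coordinate $\theta\in S^1=\mathbb R/\mathbb Z$.

**Circle maps.** For $N\ge2$, let $q$ be a smooth covering of $S^1$ of degree $N$, with $q'>0$, such that:

* $q(\theta)=\theta/2$ on $[-\frac18,\frac18]$;
* $q$ maps $[-\frac17,\frac17]$ bijectively onto $[-\frac18,\frac18]$;
* $q$ is affine on $[\frac17,\frac67]$.

The slope on the last interval is $\frac75(N-\frac14)\ge\frac65N$. So the points whose first $n$ iterates stay in that interval have measure at most $(\frac56)^n$.

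By interpolating lifts, choose a smooth family $q_z$, $z\in M$, of such degree $N$ coverings with positive derivative, as follows. On $I_P\times X$ take $q_z(\theta)=N\theta$. On the slab $I_0\times Y$ take
$$q_z=q+\sum_k\beta(L^kx)\,\omega_k',\qquad|\omega_k'|\le\delta L^{-k^{3/2}}.$$
On $(I_A\cup I_B)\times Y$ and on $I_P\times(Y_0\cup H)$ take $q_z=q$.

**The exchange.** Let $\Theta$ be a diffeomorphism of $M\times S^1$ that rotates the pair $(y_1-y_1^*,\theta)$ through an angle depending only on $x$ and on $|(y-y^*,\theta)|$. The angle is $\pi/2$ when $x\in I_P$ and $|(y-y^*,\theta)|\le3r_*$. It vanishes unless $x$ is near $I_P$ and $|(y-y^*,\theta)|<4r_*$. Define
$$\hat f=\big[(z,\theta)\mapsto(f(z),q_z(\theta))\big]\circ\Theta.$$
This is a $C^\infty$ local diffeomorphism.

**Almost every point is trapped.** The map $\Theta$ preserves $x$ and moves $y$ only within $Z\subset X$. So Lemma 4, formula (8) and the argument of Lemma 5 apply to $\hat f$.

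Consider an untrapped orbit with infinitely many returns. Eventually it returns only over ramps. By Lemma 3 its fibre coordinate then avoids $X$, so its projection to $M$ is an $F$-orbit that meets $S$. Thus every untrapped orbit in $Q'\times S^1$ meets the null set $((K\times Y)\cup S)\times S^1$. Almost every point is therefore trapped, and property 2 follows as in §5.

**Exponents.** Choose all the $\omega_k$ and $\omega_k'$ independently and uniformly. Fix an initial point in $\Omega_{k_0}\times S^1$, and condition on the parameters of index less than $k$.

At $z_k$, the pair $(y,\theta)$ has density at most $\exp(O(k^{3/2}))$. For $y$ this was shown in §4. For $\theta$, the $O(k)$ applications of $q$ after the fold multiply the bound by only $\exp(O(k))$. Applying the fixed diffeomorphism $\Theta$ preserves a bound of this form. So the marginal distribution of $\theta$ has such a bound, and keeps it under the next $m_k$ applications of $\theta\mapsto N\theta$.

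The map $q$ is then applied $3k^2$ times. The probability that $\theta$ stays in $[\frac17,\frac67]$ for the first $\lceil k^{7/4}\rceil$ of these steps is at most
$$\exp(O(k^{3/2}))\,(5/6)^{k^{7/4}},$$
which is summable. By the Borel–Cantelli lemma and Fubini's theorem, we can fix the parameters so that, along almost every orbit, this happens for only finitely many $k$.

For all large $k$, the circle maps of the $k$-th excursion then contribute the derivative
$$\exp\big((\log N-3\log2+o(1))k^2\big).$$
Moreover $|\theta|<r_*$ at $z_{k+1}$. So $\Theta$ eventually acts exactly once in each excursion, as a quarter turn that exchanges the $y_1$ and $\theta$ axes.

The excursion matrices therefore have the form (10), with $\eta=0$ and no off-diagonal factors. Their permutation is $\sigma$ composed with this exchange, which is a single cycle on the $d+1$ axes. Only the rate of the circle maps depends on $N$, so the mean rate $\bar\nu$ is positive for large $N$. By the moving basis argument and Lemma 8, almost every point is regular, with all exponents equal to $\bar\nu/4>0$. ∎

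## 7. What remains open

The examples use an infinitely flat fold, so they are not real analytic, and we make no claim that they persist under perturbation. They do not decide the conjecture for analytic maps or for generic smooth maps. Nor do they decide it for local diffeomorphisms with only positive exponents in dimensions two and three.

## References

[ABV] J. Alves, C. Bonatti, M. Viana, *SRB measures for partially hyperbolic systems whose central direction is mostly expanding*, Invent. Math. 140 (2000).

[BB] S. Ben Ovadia, D. Burguet, *Generalized u-Gibbs measures for $C^\infty$ diffeomorphisms*, arXiv:2506.18238.

[BCS] J. Buzzi, S. Crovisier, O. Sarig, *Another proof of Burguet's existence theorem for SRB measures of $C^\infty$ surface diffeomorphisms*, arXiv:2201.03165.

[BO] S. Ben Ovadia, *Hyperbolic SRB measures and the leaf condition*, Comm. Math. Phys. 387 (2021).

[Bo] J. Bochi, *Genericity of zero Lyapunov exponents*, Ergodic Theory Dynam. Systems 22 (2002).

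[Bu1] D. Burguet, *Entropy of physical measures for $C^\infty$ dynamical systems*, Comm. Math. Phys. 375 (2020).

[Bu2] D. Burguet, *SRB measures for $C^\infty$ surface diffeomorphisms*, Invent. Math. 235 (2024).

[CDP] V. Climenhaga, D. Dolgopyat, Ya. Pesin, *Non-stationary non-uniform hyperbolicity: SRB measures for dissipative maps*, Comm. Math. Phys. 346 (2016).

[CLP] V. Climenhaga, S. Luzzatto, Ya. Pesin, *SRB measures and Young towers for surface diffeomorphisms*, arXiv:1904.00034.

[CP] V. Climenhaga, Ya. Pesin, *Hadamard–Perron theorems and effective hyperbolicity*, arXiv preprint (2013); Ergodic Theory Dynam. Systems 36 (2016).

[CV] E. Colli, E. Vargas, *Non-trivial wandering domains and homoclinic bifurcations*, Ergodic Theory Dynam. Systems 21 (2001).

[De] A. Delplanque, *Hyperbolic absolutely continuous invariant measures for $C^r$ one-dimensional maps*, arXiv:2410.23021.

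[Hi] M. Hirsch, *Differential Topology*, Springer, 1976.

[Ki] Yu. Kifer, *Large deviations in dynamical systems and stochastic processes*, Trans. Amer. Math. Soc. 321 (1990).

[KLNS] S. Kiriki, X. Li, Y. Nakano, T. Soma, *Non-existence of Lyapunov exponents in the Newhouse domain*, arXiv:2604.10913.

[KS] S. Kiriki, T. Soma, *Takens' last problem and existence of non-trivial wandering domains*, Adv. Math. 306 (2017).

[LY] F. Ledrappier, L.-S. Young, *The metric entropy of diffeomorphisms I*, Ann. of Math. 122 (1985).

[Pi] V. Pinheiro, *Lift and synchronization*, arXiv:1808.03375.

[Pl] R. Plykin, *Sources and sinks of A-diffeomorphisms of surfaces*, Mat. Sb. 94 (1974).

[Ru] D. Ruelle, *Ergodic theory of differentiable dynamical systems*, Publ. Math. IHÉS 50 (1979).

[Ts] M. Tsujii, *Regular points for ergodic Sinai measures*, Trans. Amer. Math. Soc. 328 (1991).

[Vi] M. Viana, *Dynamics: a probabilistic and geometric perspective*, Proc. ICM Berlin 1998, Vol. I.

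[Yo] L.-S. Young, *Some large deviation results for dynamical systems*, Trans. Amer. Math. Soc. 318 (1990).
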